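\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmintro}{Theorem}
\newtheorem*{propintro}{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{question}[thm]{Question}

\swapnumbers
\theoremstyle{definition}
\newtheorem{setup}[thm]{Notation and hypotheses}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\aj}{\mathrm{aj}}
\newcommand{\elm}{\mathrm{elm}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\ad}{ad}

\newcommand{\marque}{\medskip\refstepcounter{thm}\noindent\textbf{\thethm. }}
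\newcommand{\voir}{\textit{see }}

\begin{document}

\title[K\"ahler structures on moduli spaces of bundles]{K\"ahler structures on moduli spaces of rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $X$ and $N$ be compact K\"ahler manifolds. They are \textit{symplectically deformation equivalent} if, after identifying them by a diffeomorphism, a K\"ahler form of $X$ can be joined to a K\"ahler form of $N$ by a path of symplectic forms. This holds when $X$ and $N$ are fibres of a smooth projective family over a connected base, but the definition provides no such family.

The following results describe $X$ when $N$ is a given Fano manifold.

If $N$ is a projective space or a quadric of odd dimension, then $X$ is isomorphic to $N$ as soon as it is diffeomorphic to $N$ (\voir\cite{HK57}, \cite{Ya77} and \cite{Br64}). If $N$ is an irreducible Hermitian symmetric space and $X$ is a K\"ahler deformation of $N$, the same conclusion holds (\voir\cite{HM98}).

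If $N$ is any Fano manifold and $X$ is symplectically deformation equivalent to $N$, then $X$ is uniruled (\voir\cite{Ko98} and \cite{Ru99}). According to a recent preprint, $X$ is rationally connected when it is projective (\voir\cite{Wu26}).

If $N$ is the moduli space of stable bundles of rank two with fixed determinant of odd degree on a curve of genus $g\ge 2$, then every small deformation of $N$ comes from a deformation of the curve (\voir\cite{NR75}). The underlying symplectic manifold is a twisted $\SU(2)$-character variety and depends only on $g$ (\voir\cite{AB83}), so one may ask whether it has other compatible complex structures. For $g=2$ it has none, because $N$ is an intersection of two quadrics in $\PP^{5}$ and Fano threefolds of index two are classified (\voir\cite{Ne68} and \cite{Is77}).

\medskip
We show that for $g\ge 5$ every K\"ahler manifold in this symplectic deformation class is the moduli space of bundles on some curve.

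\section{Statement of the results}

\begin{setup}\label{setup}
We work over $\CC$. If $C$ is a smooth projective curve and $\Lambda$ a line bundle on $C$, we write $\SU_{C}(2,\Lambda)$ for the moduli space of semistable bundles of rank two and determinant $\Lambda$.

Let $\Sigma$ be a curve of genus $g\ge 5$, let $\Lambda_{0}$ have odd degree and set $N:=\SU_{\Sigma}(2,\Lambda_{0})$. This is a Fano manifold of dimension $n:=3g-3$. Its cohomology is torsion free, $b_{3}(N)=2g$, $H^{2}(N,\ZZ)=\ZZ\alpha$ and $c_{1}(N)=2\alpha$ (\voir\cite{AB83} \S 9).

Let $X$ be a Fano manifold. Assume given an isomorphism of graded rings
$$H^{*}(X,\ZZ)\simeq H^{*}(N,\ZZ)$$
which preserves the Chern classes and the genus zero Gromov--Witten invariants of degree at most $3$. Thus $\mathrm{Pic}(X)=\ZZ H$ and $-K_{X}=2H$. Degrees are taken with respect to $H$. An irreducible rational curve of degree $1$, $2$ or $3$ is called a \textit{line}, a \textit{conic} or a \textit{cubic}.
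\end{setup}

The two main results are the following.

\begin{thmintro}[\voir Theorem \ref{principal}]
Under the hypotheses \ref{setup}, there exist a smooth projective curve $C$ of genus $g$ and a line bundle $\Lambda$ of odd degree on $C$ such that $X\simeq\SU_{C}(2,\Lambda)$.
\end{thmintro}

\begin{thmintro}[\voir Theorem \ref{symplectic}]
Let $g\ge 5$. A compact K\"ahler manifold which is symplectically deformation equivalent to $N$ is isomorphic to $\SU_{C}(2,\Lambda)$ for a smooth projective curve $C$ of genus $g$ and a line bundle $\Lambda$ of odd degree.
\end{thmintro}

\begin{rems}
The second theorem applies to every integrable complex structure compatible with the Atiyah--Bott form. The curve $C$ is unique (\voir\cite{MN68}), so the isomorphism classes of the resulting complex manifolds correspond bijectively to the curves of genus $g$.

We do not settle the cases $g=3$ and $g=4$. In these genera $N$ is covered by cubics, and the proof of Lemma \ref{morphism} does not apply.
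\end{rems}

\begin{question}
Do these theorems hold for $g=3$ and $g=4$, and for bundles of higher rank with degree prime to the rank?
\end{question}

The conics through a general point $x\in X$ are parametrised by a smooth projective surface $V_{x}$. The Gromov--Witten invariants give some intersection numbers on $V_{x}$, but only summed over its connected components. Most of the work goes into the next statement.

\begin{propintro}[\voir Proposition \ref{ruled}]
The surface $V_{x}$ is a $\PP^{1}$-bundle over a curve $C$ of genus $g$ which does not depend on $x$.
\end{propintro}

The isomorphism of the theorem sends $x$ to a bundle $E$ such that $V_{x}\simeq\PP(E)$.

\section{Conics through a general point}

\marque We begin with $N$. Let $\mathcal{E}$ be a universal bundle on $N\times\Sigma$, and let $\ad\mathcal{E}$ be its bundle of traceless endomorphisms. Write
$$c_{2}(\ad\mathcal{E})=2\alpha\otimes[\mathrm{pt}]+\eta-\beta\otimes 1$$
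with $\eta\in H^{3}(N)\otimes H^{1}(\Sigma)$ and $\beta\in H^{4}(N)$. If $\mathrm{pr}$ is the projection to $N$, then $T_{N}=-\mathrm{pr}_{!}\ad\mathcal{E}$, and the Grothendieck--Riemann--Roch formula gives (\voir\cite{Ne72})
\begin{equation}\label{chern}
\ch_{2}(N)=(g-1)\beta,\qquad \ch_{3}(N)=\tfrac{1}{3}\alpha\beta-\tfrac{1}{12}\mathrm{pr}_{*}(\eta^{2}).
\end{equation}
The last term is a combination of products of classes in $H^{3}(N)$.

\marque\label{hecke} Let $P\to C$ be a $\PP^{1}$-bundle over a curve of genus $g$ and let $q\in C$. For $z\in P_{q}$, the \textit{elementary transform} $\elm_{z}P$ is obtained by blowing up $z$ and contracting the strict transform of $P_{q}$. We mark on it the image of the contracted curve. As $z$ varies we get a \textit{Hecke family} of pointed $\PP^{1}$-bundles, parametrised by $P_{q}$. We use the following facts (\voir\cite{NR78} \S 5, \cite{HR04} and \cite{Su05} Theorem 1).

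(a) At a member $(\PP(E),v)$, the Kodaira--Spencer class of the family in
$$H^{1}(C,\ad E)=H^{0}(\PP(E),T_{\PP(E)/C}\otimes K_{C})^{*}$$
is a nonzero multiple of the evaluation at $v$.

(b) If a member is $\PP(E)$ with $E$ general in $\SU_{C}(2,\Lambda)$, where $\Lambda$ has any degree, then the family lifts to a rational curve of anticanonical degree $4$ through $[E]$, contained in the stable locus. It is called a \textit{Hecke curve}.

(c) The conics through a general point $[E]\in N$ are the Hecke curves. They are parametrised bijectively by $\PP(E)$, and their cotangent lines at $[E]$ form the line bundle $T_{\PP(E)/\Sigma}\otimes K_{\Sigma}$.

\medskip

For lines, the next lemma is the argument of Koll\'ar and Ruan. The positivity of one-point descendants is also the tool of \cite{Wu26}.

\begin{lem}\label{odd}
No line and no cubic passes through a general point of $X$.
\end{lem}

\begin{proof}
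Suppose first that $X=N$; we use Sun's degree formula. A morphism $\PP^{1}\to N$ of degree $e$ gives a bundle $\mathcal{E}$ on $\PP^{1}\times\Sigma$ with $4c_{2}-c_{1}^{2}=2e$. If $\mathcal{E}$ is balanced on a general $\PP^{1}\times\{q\}$, a twist of it has $c_{1}^{2}=0$ and $e$ is even. Otherwise there is an exact sequence
$$0\to\OO(j)\boxtimes L\to\mathcal{E}\to(\OO(j')\boxtimes L')\otimes I_{Z}\to 0$$
with $j>j'$ and $Z$ finite, and $e=2\,\mathrm{length}(Z)+(j-j')(\deg L'-\deg L)$. A line subsheaf $L$ of a general bundle $E$ satisfies $\deg E-2\deg L\ge g-1$. A rational curve of odd degree through a general point of $N$ therefore has degree at least $g-1\ge 4$.

Now consider the invariants
$$I_{e}:=\int_{[\overline{M}_{0,1}(X,e)]^{\mathrm{vir}}}\psi^{2e-2}\,\ev^{*}[\mathrm{pt}],$$
where $\psi$ is the cotangent line class. They are determined by the invariants without descendants of degree at most $e$ (\voir\cite{KM98}). Hence $I_{1}=I_{3}=0$. Let $x\in X$ be general, so that all rational curves of degree at most $3$ through $x$ are free, and let $V^{e}$ be the fibre of $\ev$ over $x$. Then $I_{1}$ is the number of lines through $x$, so there are none. It follows that $V^{2}$ is a smooth projective surface which parametrises birational maps from $\PP^{1}$.

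A point of $V^{3}$ is either a birational map onto a cubic, or a pointed conic with a line attached. The points of the first kind form a smooth open subset of dimension $4$; let $T$ be its closure. On the closed set $\partial$ of points of the second kind, $\psi$ is pulled back from $V^{2}$. The virtual class of $V^{3}$ is the sum of $[T]$ and a class supported on $\partial$, so $I_{3}=\psi^{4}\cdot T$.

On each component of $V^{2}$ or $T$ we have $e^{2}\psi=\mathcal{H}+\Delta$. Here $\mathcal{H}$ is the direct image of $H^{2}$ from the universal curve, which is nef and big, and $\Delta$ is an effective divisor supported on the reducible curves (\voir\cite{Pa99} Lemma 2.2.2). Thus $\psi$ is nef on $V^{2}$, hence on $\partial$, and so it is nef and big on each component of $T$. Since $I_{3}=0$, the set $T$ is empty.
\end{proof}

\marque Let $x\in X$ be general and set $V_{x}:=V^{2}$. The \textit{tangent map} $\tau$, from $V_{x}$ to the space $\PP(T_{x}X)$ of lines in $T_{x}X$, is a finite morphism with $\tau^{*}\OO(1)=\psi$ (\voir\cite{Ke02} Theorems 3.3 and 3.4). It maps each component of $V_{x}$ birationally onto its image (\voir\cite{HM04} Theorem 1).

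For $\kappa\in H^{k}(X)$, let $t(\kappa)\in H^{k-2}(V_{x})$ be obtained by pulling $\kappa$ back to the universal curve and integrating along the fibres. Druel's computation of the first Chern class of a family of minimal rational curves (\voir\cite{Dr06} \S 4 and Proposition 4.2) gives, in anticanonical degree $4$,
\begin{equation}\label{canonical}
\psi=\tfrac{1}{4}t(H^{2}),\qquad -K_{V_{x}}=\psi+t(\ch_{2}(X)).
\end{equation}
Let $J:=H_{3}(X,\RR)/H_{3}(X,\ZZ)$ be the intermediate Jacobian of one-cycles. The Abel--Jacobi map $\aj:V_{x}\to J$ is defined up to a translation on each component, and it induces $t$ on $H^{1}(J)=H^{3}(X)$.

\begin{lem}\label{numbers}
There is a principal polarisation $\theta$ on $J$ such that, if $\gamma\in H_{2}(J,\ZZ)$ is the minimal class $\theta^{g-1}/(g-1)!$, then
$$\psi^{2}=8(g-1),\qquad(\aj^{*}\theta)^{2}=0,\qquad\aj_{*}\psi=-\aj_{*}K_{V_{x}}=2\gamma.$$
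\end{lem}

\begin{proof}
Suppose first that $X=N$. Then $V_{x}=\PP(E)$ and $\psi=-K_{V_{x}/\Sigma}+K_{\Sigma}$, by \ref{hecke}(c). The class $c_{2}(\mathcal{E})$ identifies $J$ with the Jacobian of $\Sigma$ (\voir\cite{MN68}). If $\ell$ is a Hecke curve at $q$, then, up to a twist from $\ell$, the bundle $\mathcal{E}_{|\ell\times\Sigma}$ is the kernel of a surjection from a constant family onto $\OO_{\ell\times\{q\}}(1)$. The direct image of its second Chern class in $\mathrm{Pic}(\Sigma)$ is therefore $q$ plus a constant. So $\aj$ is the projection to $\Sigma$ followed by the Abel map, and the formulas hold for the usual polarisation $\theta\in\bigwedge^{2}H^{3}(N,\ZZ)$.

The form $\int\kappa\kappa'\alpha^{n-3}$ on $H^{3}(N)$ is invariant under the mapping class group of $\Sigma$, so its dual is proportional to $\theta$ (\voir\cite{Th92}). On any $X$ as in \ref{setup}, the group $H^{3}(X)$ is primitive and $h^{3,0}=0$. The Hodge--Riemann relations then show that $\theta$ is a principal polarisation for $X$, as it is for $N$.

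Finally, the integral of $t(\kappa_{1})\cdots t(\kappa_{k})$ over $V_{x}$ is the degree two Gromov--Witten invariant with insertions $[\mathrm{pt}],\kappa_{1},\ldots,\kappa_{k}$. By (\ref{canonical}), all the formulas of the lemma are identities between such integrals.
\end{proof}

\begin{prop}\label{conicbundles}
Let $V_{1},\ldots,V_{m}$ be the components of $V_{x}$ on which $\aj$ is not constant. Each $V_{i}$ has a fibration $f_{i}:V_{i}\to C_{i}$ over a smooth curve of genus $g_{i}\ge 1$, whose general fibre is mapped isomorphically by $\tau$ onto a smooth plane conic. Moreover $(J,\theta)$ is the product of the Jacobians of the $C_{i}$, and $\aj$ induces on $C_{i}$ an Abel embedding in a translate of the corresponding factor. In particular $\sum g_{i}=g$.
\end{prop}

\begin{proof}
The class $\aj^{*}\theta$ is nef and has square zero, so $\aj(V_{i})$ is a curve. Let $f_{i}:V_{i}\to C_{i}$ be the Stein factorisation, $F_{i}$ a general fibre and $d_{i}:=\psi\cdot F_{i}$. Contracting the class of $C_{i}$ in $H_{2}(J,\ZZ)=\bigwedge^{2}H_{1}(J,\ZZ)$ with $\theta$ gives a nonzero endomorphism $\nu_{i}$ of $H_{1}(J,\ZZ)$, which is self-adjoint and nonnegative for the metric defined by $\theta$. The class $\gamma$ gives the identity. By Lemma \ref{numbers},
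$$\sum d_{i}\nu_{i}=2\,\mathrm{id}=\sum(-K_{V_{i}}\cdot F_{i})\nu_{i}.$$
The product of the nonzero eigenvalues of $\nu_{i}$ is a positive integer, so one of them is at least $1$. Hence $d_{i}\le 2$. Since $\tau$ is birational on $F_{i}$, this curve is rational and $-K_{V_{i}}\cdot F_{i}=2$. Then $\sum(2-d_{i})\nu_{i}=0$, so $d_{i}=2$ for all $i$, and $\sum[C_{i}]=\gamma$.

By the criterion of Matsusaka and Ran, an effective one-cycle of class $\gamma$ is a sum of distinct smooth curves, and $(J,\theta)$ is the product of their Jacobians (\voir\cite{BL04} 11.8.1). This gives the remaining assertions.
\end{proof}

\marque\label{family} We fix $i$ and write $f:V_{i}\to C$ for $f_{i}$. As $\psi$ is ample of degree $2$ on the fibres, a singular fibre consists of two $(-1)$-curves of degree $1$. Hence $\psi=-K_{V_{i}/C}+f^{*}A$ for a divisor $A$ on $C$. If $a:=\deg A$ and $s$ is the number of singular fibres, then
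\begin{equation}\label{invariants}
\psi_{|V_{i}}^{2}=4a-s,\qquad p_{a}(Z)=2g_{i}-1+a\quad\text{for }Z\in|\psi_{|V_{i}}|.
\end{equation}
Let $M$ be the component of the space of free conics which contains those parametrised by $V_{i}$. It is smooth of dimension $n+1$. Let $U\to M$ be the universal $\PP^{1}$-bundle. The evaluation $\ev:U\to X$ is smooth, and we write $U_{y}$ for its fibre over $y$. We identify a conic $\ell\in M$ with its normalisation, and we still write $\psi$ for $\omega_{U/M}$.

\begin{lem}\label{constantcurve}
For general $x$ we have $U_{x}=V_{i}$. The curve $C$ does not depend on $x$, and $f$ is induced by a morphism $p:M\to C$.
\end{lem}

\begin{proof}
The Abel--Jacobi map is defined on $M$. Monodromy permutes the components of $U_{x}$ transitively and preserves their classes $\aj_{*}\psi$. By Proposition \ref{conicbundles}, no other component of $V_{x}$ has the same class as $V_{i}$. So $U_{x}=V_{i}$.

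The curves $\aj(U_{x})$ are Abel curves of a fixed factor of $J$. By the Torelli theorem they are, for general $x$, translates of a single curve $C$. The translation defines a rational map from $X$ to the quotient of $J$ by the stabiliser of $C$, and this map is constant because $X$ is Fano.
\end{proof}

\marque\label{standard} Let $\ell\simeq\PP^{1}$ be an immersed curve in a complex manifold $Y$. It is \textit{standard} if
$$T_{Y|\ell}\simeq T_{\ell}\oplus(B\otimes\OO(1))\oplus\OO^{\oplus k}$$
for a vector space $B$. Let $T^{+}$ be the sum of the first two terms and $S:=H^{0}(\ell,\OO(1))$, and let $s_{y}\in S$ be a nonzero section vanishing at $y\in\ell$. For \textit{every} $y\in\ell$, the deformations of $\ell$ through $y$ form a smooth germ with tangent space $B\otimes s_{y}$. The tangent map immerses this germ in $\PP(T_{y}Y)$, with affine tangent space $T^{+}_{y}$.

The second fundamental forms of these germs define a section $\II$ of
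$$\mathrm{Sym}^{2}(B\otimes\OO(-1))^{*}\otimes(T_{Y|\ell}/T^{+})\otimes T_{\ell}^{*}.$$
This bundle is trivial, so $\II$ is constant along $\ell$. This observation is due to Mok (\voir\cite{Mo08}).

A general $\ell\in M$ is standard with $\dim B=2$ (\voir\cite{Ko96} IV 2.9). The space $B\otimes S$ is contained in the tangent space of $M$ at $\ell$, and $dp$ restricts to a nonzero bilinear form
$$b:B\otimes S\longrightarrow T_{p(\ell)}C.$$
Let $M^{\circ}\subset M$ be the dense open set of standard conics at which $b$ has its generic rank, and let $U^{\circ}$ be its inverse image in $U$.

\section{A Chern class obstruction}

\marque We show in this section that $b$ has rank two on $M^{\circ}$. Let $Q\subset\PP^{4}$ be a smooth quadric. Let $(\ell,x)$ be a general point of $U$ and set $q:=p(\ell)$.

\begin{lem}\label{quadric}
Assume that $b$ has rank one. Then there exist a rational map $\varphi:Q\dashrightarrow X$, a line $\lambda\subset Q$ and a point $o\in\lambda$ with the following properties. The map $\varphi$ is regular along $\lambda$ and immersive at $o$, it sends $(\lambda,o)$ to $(\ell,x)$, and it maps the lines near $\lambda$ birationally onto conics of $p^{-1}(q)$.
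\end{lem}

\begin{proof}
Let $M_{q}\subset M^{\circ}$ be the fibre of $p$ over $q$ and $U_{q}$ its inverse image in $U$. They are smooth of dimensions $n$ and $n+1$. Let $B'\subset B$ be the line such that $b(B'\otimes S)=0$. The lines $B'\otimes s_{y}$ form a line subbundle $\mathcal{Y}\subset T_{U_{q}}$. It is killed by the differential of $\ev_{|U_{q}}$, and it is the whole kernel except at one point of each conic.

Since $\mathcal{Y}$ is nowhere tangent to $\ell$, its local leaf spaces glue along $\ell$. We obtain a complex manifold $Y$ of dimension $n$ and a submersion onto $Y$ from a neighbourhood of $\ell$ in $U_{q}$, which embeds $\ell$. The evaluation factors through a holomorphic map $Y\to X$, which is a local isomorphism at the point $x\in\ell$. The normal bundle of $\ell$ in $Y$ is the quotient of a trivial bundle of rank $n$ by $\mathcal{Y}_{|\ell}\simeq\OO(-1)$. Hence
$$T_{Y|\ell}\simeq\OO(2)\oplus\OO(1)\oplus\OO^{\oplus n-2},$$
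and $M_{q}$ parametrises all the small deformations of $\ell$ in $Y$.

By \ref{standard}, the tangent directions of these deformations at a point $y\in Y$ form a germ of curve in $\PP(T_{y}Y)$. For general $y$ it is a germ of a smooth plane conic, by Proposition \ref{conicbundles}. The second fundamental form is constant along $\ell$, so it vanishes nowhere on $\ell$. After shrinking $Y$, each germ therefore has a smooth osculating conic, and lies on it by continuity. These conics span a subbundle $\mathcal{F}\subset T_{Y}$ of rank three and define a nondegenerate conformal structure on it. On $\ell$ and its deformations, $\mathcal{F}$ is generated by $T^{+}$ and the image of $\II$. So it is isomorphic to $\OO(2)\oplus\OO(1)\oplus\OO$, and $T_{Y}/\mathcal{F}$ is trivial.

We now use the degree arguments of \cite{HM98}, \cite{Ye94} and \cite{Be01}. On each of these curves the bundles $T_{\ell}\otimes\mathcal{F}$ and $T_{\ell}\otimes\mathcal{F}\otimes\mathcal{F}$ are ample, so they have no nonzero map to a trivial bundle. The tangent directions of the curves span $\mathcal{F}$. It follows first that the bracket $\bigwedge^{2}\mathcal{F}\to T_{Y}/\mathcal{F}$ vanishes, so that $\mathcal{F}$ is integrable. It follows next that the Cotton tensor of the leaf containing $\ell$, which is a section of $(\mathcal{F}^{*})^{\otimes 3}$, vanishes. This leaf is thus a conformally flat threefold, and a simply connected neighbourhood of $\ell$ in it has a locally biholomorphic developing map to $Q$. The anticanonical degree of $\ell$ in the leaf is $3$, so $\ell$ is mapped isomorphically onto a line $\lambda$. Inverting the developing map near $\ell$ gives a holomorphic map $\varphi:\Omega\to X$ on a neighbourhood $\Omega$ of $\lambda$, with the stated properties.

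It remains to see that $\varphi$ is rational. The set $\Omega$ contains a second line $\lambda'$ meeting $\lambda$, and $\lambda\cup\lambda'$ is a plane section of $Q$. Projection from a general point of this plane is a double cover $Q\to\PP^{3}$, under which $\lambda\cup\lambda'$ is the inverse image of a line. Let $w$ be a nonzero anti-invariant rational function on $Q$. A meromorphic function on $\Omega$ can be written $w_{0}+w_{1}w$ near $\lambda\cup\lambda'$, with $w_{0}$ and $w_{1}$ meromorphic near a line of $\PP^{3}$. Such functions are rational (\voir\cite{Ba68}).
\end{proof}

\begin{lem}\label{morphism}
The map $\varphi$ of Lemma \ref{quadric} is a morphism, and $\varphi^{*}H=\OO_{Q}(2)$.
\end{lem}

\begin{proof}
The class of $\varphi^{*}H$ is computed on $\lambda$. If $\Gamma\subset Q$ is a smooth rational curve through $o$, then $\varphi_{|\Gamma}$ extends to a nonconstant morphism of degree at most $2\deg\Gamma$. Equality holds if and only if $\Gamma$ avoids the indeterminacy locus. By Lemma \ref{odd}, this degree is neither $1$ nor $3$.

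Suppose that $o'$ is a point of indeterminacy. By the above, it lies on no line through $o$. The smooth conics of $Q$ through $o$ and $o'$ then have tangent directions which are dense in $\PP(T_{o}Q)$, and $\varphi$ has degree $2$ on each of them. So $\tau(V_{x})$ contains the plane $\PP(d\varphi(T_{o}Q))$, which passes through $\tau(\ell)$. But $\tau(\ell)$ is a general point of the irrational surface $\tau(V_{i})$, and lies on no other component of $\tau(V_{x})$. This is a contradiction.
\end{proof}

\begin{prop}\label{ranktwo}
The form $b$ is nondegenerate on $M^{\circ}$.
\end{prop}

\begin{proof}
Suppose not, and let $\varphi:Q\to X$ be the morphism constructed above. The lines of $Q$ through $o$ define a nonconstant map from a rational curve to $V_{x}$, whose image is the fibre $F:=f^{-1}(q)$. By (\ref{canonical}),
$$t(\ch_{2}(X))\cdot F=(-K_{V_{x}}-\psi)\cdot F=0.$$
So $\varphi^{*}\ch_{2}(X)$ has degree zero on the cone swept out by these lines. Since $b_{4}(Q)=1$, we get $\varphi^{*}\ch_{2}(X)=0$. The relations (\ref{chern}) hold on $X$ and $H^{3}(Q,\QQ)=0$, so $\varphi^{*}\ch_{3}(X)=0$ as well. Newton's formula now gives
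$$\int_{Q}c_{3}(\varphi^{*}T_{X})=\frac{1}{6}\int_{Q}c_{1}(\varphi^{*}T_{X})^{3}=\frac{4^{3}\cdot 2}{6}=\frac{64}{3},$$
which is not an integer.
\end{proof}

\section{Structure of the surface $V_{x}$}

\marque\label{mapc} We keep the notation of \ref{family} and \ref{standard}. Let $\varepsilon:=(\ev,p):U\to X\times C$, and let $\mathcal{N}_{\ell}$ be the cokernel of $T_{\ell}\to T_{X|\ell}$. The tangent spaces of $M$ and $U_{y}$ at $\ell$ are $H^{0}(\mathcal{N}_{\ell})$ and $H^{0}(\mathcal{N}_{\ell}(-y))$ (\voir\cite{Dr06} \S 3). Let $\xi\in H^{0}(\mathcal{N}_{\ell}(-y))$ satisfy $dp(\xi)=0$, and let $\rho\in H^{0}(\ell,\OO(y))$. Then $dp(\rho\xi)$ depends only on the polar part of $\rho$, which is a tangent vector to $\ell$ at $y$. This defines a map
$$c:\ker d\varepsilon\longrightarrow\psi\otimes p^{*}T_{C}.$$
By Proposition \ref{ranktwo}, $\varepsilon$ is a submersion and $c$ is an isomorphism at every point of $U^{\circ}$.

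\begin{lem}\label{lowerbound}
We have $a\ge 2g_{i}-2+s$.
\end{lem}

\begin{proof}
The natural map $\OO(-K_{V_{i}/C})\to T_{V_{i}}$ takes values in $\ker df$ and vanishes at the nodes of the fibres. Composing it with $c$ gives a nonzero section of $\psi+K_{V_{i}/C}-f^{*}K_{C}=f^{*}(A-K_{C})$, which vanishes on the $s$ singular fibres.
\end{proof}

\marque A covector $u\in T^{*}_{y}X$ defines a section $\sigma_{u}$ of $\psi$ on $U_{y}$. Let $F\simeq\PP^{1}$ be the fibre of $\varepsilon$ over a general point $(y,q)$. On $F$, the map $c$ is a nonzero map between line bundles of degree $2$, hence an isomorphism. So $c^{-1}\sigma_{u}$ is a vector field on $F$ with values in $K_{C,q}$. Let
$$h(u,q)\in K_{C,q}^{\otimes 2}$$
be its discriminant, that is, the square of its derivative at one of its zeros. This is a quadratic form in $u$, and $h$ is a rational section of $\mathrm{Sym}^{2}T_{X}\boxtimes K_{C}^{\otimes 2}$ on $X\times C$. It plays the part of the Hitchin map, whose relation with Hecke curves is studied in \cite{HR04}.

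For $\ell\in M^{\circ}$ set $W:=H^{0}(\ell,\Omega_{X|\ell})$. Evaluation at $y\in\ell$, written $u\mapsto u_{y}$, identifies $W$ with the annihilator of $T^{+}_{y}$.

\begin{prop}\label{discriminant}
If $\ell\in M^{\circ}$ and $u\in W$, then the rational quadratic differential $h(u_{y},\cdot)$ on $C$ does not depend on $y\in\ell$.
\end{prop}

\begin{proof}
Let $D\subset X\times C$ be a prime divisor which dominates $C$. We claim that $h$ has no pole along $D$. The fibre of $D$ over $p(\ell)$ is an ample divisor of $X$, so it meets $\ell$. The open set $\varepsilon(U^{\circ})$ therefore contains a general point $(y,q)$ of $D$. Let $w\in U^{\circ}$ lie above it.

The tangent map is an immersion at $w$, so there is a covector $u_{0}\in T_{y}^{*}X$ such that $\sigma_{u_{0}}$ has a simple zero at $w$ on the fibre of $\varepsilon$. This zero varies holomorphically with the point of $T^{*}X\times C$ near $(u_{0},q)$. Since $c$ is invertible near $w$, the derivative of $c^{-1}\sigma$ at this zero is holomorphic too. Its square is $h$. As $h$ is quadratic in the covector, the claim follows.

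Thus, for general $q$, the function $h(\cdot,q)$ is regular on $T^{*}X$. It is constant on the complete curve $y\mapsto u_{y}$.
\end{proof}

\begin{lem}\label{nodal}
Let $v=(\ell,y)\in U$ and $u\in W$ be general. The curve $Z_{u}\subset U_{y}$ defined by $\sigma_{u_{y}}$ is irreducible and has degree two over $C$. Its only singularity is a node at $v$.
\end{lem}

\begin{proof}
The rational curves of $U_{y}$ lie in fibres of $f$, so the surface $\tau(U_{y})$ is not covered by lines. Its dual variety is therefore a hypersurface, and $[u_{y}]$ is a general point of it. By reflexivity, $Z_{u}$ has a node at $v$ and no other singularity in the open set where $\tau$ is an isomorphism onto a smooth surface. A singular point outside this set would put $[u_{y}]$ in the dual variety of one of finitely many curves or points. By biduality, none of these contains the dual of $\tau(U_{y})$.

The covectors whose section vanishes on some component of a fibre of $f$ form a subset of codimension at least two. Hence $Z_{u}$ is finite of degree two over $C$. If it were reducible, it would consist of two sections meeting transversally at $v$ and nowhere else. Then (\ref{invariants}) would give $a=1$ and $\psi\cdot Z_{u}\le 4$. But both sections pass through $v$, so $\tau$ maps them birationally onto irrational curves, each of degree at least three.
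\end{proof}

\marque\label{isometry} Let $k:=\CC(C)$ and fix a nonzero rational $1$-form on $C$. Let $\ell\in M$ and $y\in\ell$ be general. The generic fibre of $U_{y}\to C$ is isomorphic to $\PP^{1}_{k}$. Its vector fields form a three-dimensional quadratic space $\mathfrak{g}_{y}$ over $k$, the form being the discriminant. The generic fibre is the conic of isotropic lines in $\mathfrak{g}_{y}$, and a vector field vanishes at a point if and only if it is orthogonal to the corresponding line. Let
$$\phi_{y}:W\otimes_{\CC}k\longrightarrow\mathfrak{g}_{y}$$
be the $k$-linear map sending $u\in W$ to $c^{-1}\sigma_{u_{y}}$.

The image of $\phi_{y}$ is a nondegenerate subspace. Otherwise its elements would have a common zero defined over $k$, contrary to Lemma \ref{nodal}. So $\ker\phi_{y}$ is the radical of the quadratic form $h$ on $W\otimes k$. By Proposition \ref{discriminant}, neither this form nor $\ker\phi_{y}$ depends on $y$.

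\begin{lem}\label{span}
For general $x$, the surface $\tau(V_{i})$ spans $\PP(T_{x}X)$.
\end{lem}

\begin{proof}
Let $\mathcal{G}\subset\Omega_{X}$ be the saturated subsheaf whose fibre at a general point $y$ is the annihilator of $\tau(U_{y})$. A general $\ell\in M$ avoids any given subset of codimension two, so $\mathcal{G}$ is a subbundle along $\ell$. Its fibre at a general point $y\in\ell$ is the image of $W\cap\ker\phi_{y}$, and this subspace of $W$ does not depend on $y$. Hence $\mathcal{G}_{|\ell}$ is trivial and $\det\mathcal{G}\simeq\OO_{X}$. A Fano manifold has no nonzero holomorphic form of positive degree, so $\mathcal{G}=0$.
\end{proof}

\begin{prop}\label{ruled}
For general $x$, the surface $V_{x}$ is a $\PP^{1}$-bundle over a curve $C$ of genus $g$ which does not depend on $x$.
\end{prop}

\begin{proof}
The preceding results hold for every $i$. Set $\delta_{i}:=\psi_{|V_{i}}^{2}$. By Lemma \ref{numbers}, $\sum\delta_{i}\le 8(g-1)$, with equality only if $V_{x}$ has no other component.

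Let $Z\in|\psi_{|V_{i}}|$ be a smooth curve. Lemma \ref{span} gives $h^{0}(Z,\psi)\ge 3g-4$. If $\psi_{|Z}$ is special, Clifford's theorem gives
$$\delta_{i}\ge 6g-10\ge 4g.$$
If it is not special, then by (\ref{invariants})
$$h^{0}(Z,\psi)=\delta_{i}+2-2g_{i}-a\le\tfrac{3}{4}\delta_{i}+2-2g_{i},$$
so that
$$\delta_{i}\ge 4(g-2)+\tfrac{8}{3}g_{i}.$$
Suppose that $m\ge 2$. If the first case occurs for some $i$, then $\sum\delta_{i}>4g+4(g-2)$. If it never occurs, then $\sum\delta_{i}\ge 8(g-2)+\frac{8}{3}g$. Both contradict $\sum\delta_{i}\le 8(g-1)$.

So $m=1$ and $g_{1}=g$. By Lemma \ref{lowerbound}, $\delta_{1}=4a-s\ge 8(g-1)+3s$. Therefore $s=0$ and $V_{x}=V_{1}$. The curve does not depend on $x$ by Lemma \ref{constantcurve}.
\end{proof}

\section{Proof of the results}

\begin{prop}\label{heckefamily}
Let $\ell\in M$ be general and $q:=p(\ell)$. There exist a $\PP^{1}$-bundle $P\to C$ and an isomorphism $z:\ell\to P_{q}$ such that, for infinitely many $y\in\ell$, the pointed bundle $(V_{y},\ell)$ is isomorphic to $\elm_{z(y)}P$ over $C$.
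\end{prop}

\begin{proof}
For general $y\in\ell$, let $P^{y}$ be the elementary transform of $V_{y}$ at the point $\ell$. Its fibre over $q$ is the projectivised tangent space of $V_{y}$ at this point, namely $\PP(B)$. We recover $V_{y}$ as $\elm_{z(y)}P^{y}$, where $z(y)$ is the tangent direction of the fibre of $f$:
$$z(y)=\ker b(\,\cdot\otimes s_{y})\in\PP(B).$$
The map $z:\ell\to\PP(B)$ is an isomorphism, by Proposition \ref{ranktwo}. It is enough to show that infinitely many of the $P^{y}$ are isomorphic over $C$ by maps inducing the identity on $\PP(B)$.

By Lemma \ref{nodal}, for general $u\in W$ the strict transform $Z_{u}^{y}\subset P^{y}$ of $Z_{u}$ is a smooth irreducible curve of degree two over $C$. It cuts on $\PP(B)$ the zeros of the binary form $\II(u)$, which does not depend on $y$. These curves are the general members of a linear system without fixed component, by Lemma \ref{span}.

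Fix a general point $x\in\ell$. By \ref{isometry} and Witt's theorem, there is an isometry $\mathfrak{g}_{x}\to\mathfrak{g}_{y}$ carrying $\phi_{x}$ to $\phi_{y}$. It induces a birational map $\iota_{y}:P^{x}\dashrightarrow P^{y}$ over $C$ which sends $Z^{x}_{u}$ to $Z^{y}_{u}$ for general $u$. Let $\widehat{P}^{y}\to P^{y}$ be the minimal resolution of the base points, and let $\widehat{Z}$ be the class of the resulting free system. All the base points have multiplicity one, so $K_{\widehat{P}^{y}}+\widehat{Z}$ is pulled back from $P^{y}$ and has degree zero on every component of a fibre.

We claim that $\iota_{y}$ induces an isomorphism $\widehat{P}^{x}\to\widehat{P}^{y}$. By symmetry, it suffices to show that it induces a morphism. If not, the last exceptional curve in the minimal resolution of its indeterminacy maps onto a component $\Gamma$ of a fibre of $\widehat{P}^{y}$, and $K_{\widehat{P}^{y}}\cdot\Gamma\le -1$. The two free systems have the same inverse image, so $\widehat{Z}\cdot\Gamma=0$. This contradicts the previous paragraph.

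Thus each $P^{y}$ is obtained from the fixed surface $\widehat{P}^{x}$ by contracting components of reducible fibres. There are finitely many such contractions. So there is an infinite subset of $\ell$ on which all the maps $\iota_{y'}\iota_{y}^{-1}$ are isomorphisms. They induce automorphisms of $\PP(B)$ which preserve the zeros of every form $\II(u)$.

These forms span a space of dimension at least two. Otherwise, since the general one is nondegenerate, $\tau(V_{x})$ would have a local parametrisation $r(t_{1},t_{2})\in T_{x}X$ whose derivatives $r_{11}$ and $r_{22}$ lie in $\langle r,r_{1},r_{2}\rangle$. The space $\langle r,r_{1},r_{2},r_{12}\rangle$ would then be constant, contrary to Lemma \ref{span}. The automorphisms above therefore lie in a finite group, and they are trivial on a smaller infinite subset of $\ell$.
\end{proof}

\begin{thm}\label{principal}
Under the hypotheses \ref{setup}, there exist a smooth projective curve $C$ of genus $g$ and a line bundle $\Lambda$ of odd degree on $C$ such that $X\simeq\SU_{C}(2,\Lambda)$.
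\end{thm}

\begin{proof}
By Proposition \ref{ruled}, the surfaces $V_{x}$ form a family of $\PP^{1}$-bundles over $C$, parametrised by a dense open subset of $X$. Write $V_{x}=\PP(E_{x})$.

Let $\ell\in M$ be general. The two families of pointed bundles in Proposition \ref{heckefamily} have isomorphic fibres at infinitely many points. Their scheme of isomorphisms is of finite type, so it dominates $\ell$, and they are isomorphic in an analytic neighbourhood of a general point. By \ref{hecke}(a), for general $x$ the image of the Kodaira--Spencer map
$$T_{x}X\longrightarrow H^{1}(C,\ad E_{x})$$
contains the evaluation at every general point of $V_{x}$. This map is therefore surjective, and $V_{x}$ is a general $\PP^{1}$-bundle of its parity. Choose $\Lambda$ of this parity and set $N':=\SU_{C}(2,\Lambda)$. Let $G$ be the group of two-torsion points of $\mathrm{Pic}(C)$, which acts generically freely on $N'$. We obtain a dominant rational map $X\dashrightarrow N'/G$. By \ref{hecke}(b), its restriction to a general $\ell$ lifts to a Hecke curve $\ell\to N'$.

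The $G$-torsor induced at the generic point of $X$ is given by square roots of rational functions, and it splits over a general $\ell$. Since $\ev$ is smooth and $X$ has Picard number one, a general $\ell$ meets any given prime divisor, and it does so transversally at general points. The divisors of these functions are therefore even. As $\mathrm{Pic}(X)$ is torsion free, the functions are squares. So there is a dominant lift
$$\Psi:X\dashrightarrow N'$$
whose restriction to a general $\ell$ is a Hecke curve.

Let $\Theta$ be the ample generator of $\mathrm{Pic}(N')$. We have $-K_{N'}=4\Theta$ if $\deg\Lambda$ is even and $-K_{N'}=2\Theta$ if it is odd (\voir\cite{DN89}). A Hecke curve thus has $\Theta$-degree $1$ in the first case and $2$ in the second. A general $\ell$ avoids the indeterminacy locus of $\Psi$, and $H\cdot\ell=2$. It follows that $\deg\Lambda$ is odd and that $\Psi^{*}\Theta=H$.

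Pulling back by $\Psi$ now gives an injective homomorphism of graded rings
$$\bigoplus_{j\ge 0}H^{0}(N',j\Theta)\longrightarrow\bigoplus_{j\ge 0}H^{0}(X,jH).$$
The manifolds $N'$, $N$ and $X$ have the same Chern numbers. By the Riemann--Roch formula and Kodaira vanishing, the two rings have the same Hilbert function. They are isomorphic, and $X\simeq N'$.
\end{proof}

\begin{thm}\label{symplectic}
Let $g\ge 5$. A compact K\"ahler manifold which is symplectically deformation equivalent to $N$ is isomorphic to $\SU_{C}(2,\Lambda)$ for a smooth projective curve $C$ of genus $g$ and a line bundle $\Lambda$ of odd degree.
\end{thm}

\begin{proof}
Let $X$ be such a manifold. The diffeomorphism identifies the Chern classes of $X$ and $N$. Along the path of symplectic forms, the cohomology class is a nonzero multiple of $\alpha$, hence a positive one. So $c_{1}(X)$ is a K\"ahler class and $X$ is a Fano manifold. The algebraic Gromov--Witten invariants coincide with the symplectic ones, which are constant along the path (\voir\cite{LT99} and \cite{Si99}). The hypotheses \ref{setup} are satisfied and Theorem \ref{principal} applies.
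\end{proof}

\end{document}
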